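\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\title{The Honeycomb Problem for Five, Six, and Seven Cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\begin{abstract}
We find the shortest way to enclose and separate $N$ regions of equal
area in the plane for $N=5$, $6$, and $7$, without assuming that the
regions are connected. In each case the minimizer is unique. For $N=7$
it is a regular hexagon surrounded by six congruent petals.
\end{abstract}
\maketitle

\section{Introduction}

The finite form of the honeycomb problem is to enclose and separate $N$
planar regions of unit area with the least perimeter. The case $N=2$ was
solved by Foisy, Alfaro, Brock, Hodges, and Zimba \cite{F}, the case
$N=3$ by Wichiramala \cite{W}, and the case $N=4$ by Paolini, Tamagnini,
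and Tortorelli \cite{PTa,PTo}. For $N\ge5$ there are long-standing
candidates \cite{CG}, but even the connectedness of the regions, which
is conjectured for all minimizers \cite{SM}, has been open. We solve the
problem for $N=5$, $6$, and $7$ (Theorem~\ref{thm:main}).

We follow the plan by which Hales solved the honeycomb problem in the
plane \cite{H1} and for twelve regions on the sphere \cite{H2}. Each
cell satisfies an isoperimetric inequality with correction terms that
cancel when the cells are put together. We supplement this with an exact
identity that counts the connected components of a cluster. All
numerical constants below are values of explicit formulas and can be
checked with a calculator.

\section{The hexagonal isoperimetric inequality}

We first recall the model. For a planar cell of unit area, with
perimeter $P$ and $n$ edges, Hales \cite{H1} proves
$$P\ge 2\sqrt[4]{12}-0.0505\,(n-6)-\sqrt[4]{12}\,\sum_e\tau_e ,$$
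where $\tau_e$ is a truncation of the signed area between the edge $e$
and its chord. In a sum over cells, Euler's formula disposes of the term
in $n$, and the two contributions of each edge to the last term cancel.
The pentagonal inequality of \cite{H2} has the same form.

On the outside of a finite cluster the bulges are large, and nothing
cancels them. We therefore replace $\tau_e$ by another skew-symmetric
quantity, the curvature of $e$, and treat the exterior as one more cell.

\section{The isoperimetric inequality for curves with corners}

Let $\Gamma$ be a positively oriented simple closed curve of length $P$,
enclosing an area $A$. Suppose that it consists of $n$ circular arcs or
segments $e$, of lengths $\ell_e$ and signed curvatures $\kappa_e$.
Suppose that the tangent turns through $\epsilon\pi/3$ at each of the
$n$ corners, with a fixed sign $\epsilon=\pm1$. Set
$$\sigma_e=\epsilon\Bigl(\frac{2\pi}P-\kappa_e\Bigr),\qquad
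c=\Bigl(\frac\pi6-\frac{\sqrt3}4\Bigr)^{1/2}=0.300975\ldots$$

\begin{thm}[Isoperimetric inequality with corners]\label{thm:iso}
Let $\lambda>0$. Assume that every arc satisfies
$\lambda\sigma_e\ge-1/4$, and at least one of the conditions
$\lambda\sigma_e\le0.6$ and $\sigma_e\ell_e\le3.3$. Then
$$P-\frac{4\pi A-2\epsilon\pi n\lambda^2}{P}\ \ge\
2cn\lambda+\epsilon\lambda^2\sum_e\kappa_e .$$
\end{thm}

The proof is in Section~\ref{sec:iso}.

\section{Minimizing clusters and their potential}

A \emph{cluster} is a finite family of disjoint sets of finite area and
perimeter, called \emph{regions}. Let $P_i$ be the perimeter of the
$i$th region and $B$ the perimeter of their union. The perimeter of the
cluster is $L=\frac12(B+\sum P_i)$.

We use the following results of \cite{M,CH}; see also
\cite[Sec.~2]{PTa}. Minimizers exist for all prescribed areas. The
boundary of a minimizer is a finite graph of circular arcs and segments,
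meeting in threes at $120^\circ$. Each region has a \emph{pressure}
$p_i$, and the complement of the cluster has pressure $0$. An edge
between regions $i$ and $j$ has curvature $p_i-p_j$ as seen from $i$.

The graph is connected, since otherwise one part could be translated
until it touched another, against regularity. A bounded face of the
graph is a component of a region or an empty chamber. If there are $M$
bounded faces, there are $2(M-1)$ vertices and $3(M-1)$ edges. For a
bounded face $f$ with $n_f$ edges, the Gauss--Bonnet formula reads
\begin{equation}\label{eq:GB}
\sum_{e\subset\partial f}\kappa_e\ell_e=(6-n_f)\pi/3 .
\end{equation}

We attach to the cluster a potential $\Phi$. It is an Airy stress
function, and is a form of Moukarzel's reciprocal figure \cite{Mo};
compare the spherical Voronoi clusters of \cite{MN}. Let $w$ be a point
of an edge between faces $f$ and $g$, and let $\nu$ be the unit normal
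at $w$ pointing into $f$. The polynomial
$$\nu\cdot(z-w)-\tfrac12(p_f-p_g)|z-w|^2$$
vanishes on the edge and does not depend on $w$. The three polynomials
around a vertex add up to zero. Hence there are polynomials
$\Phi_f=-\frac12p_f|z|^2+\text{(affine)}$, with $\Phi_f=0$ for the
unbounded face, whose differences $\Phi_f-\Phi_g$ across edges are these
polynomials. They fit together into a continuous function $\Phi$. For
adjacent faces we have, identically in the plane,
\begin{equation}\label{eq:norm}
|\nabla(\Phi_f-\Phi_g)|^2+2(p_f-p_g)(\Phi_f-\Phi_g)=1 .
\end{equation}

Two faces share at most one edge, by a standard argument. Two common
edges would lie on the same circle or line $\Phi_f=\Phi_g$. The part of
the cluster between them could slide along it, keeping all areas and
the perimeter, until regularity failed. Thus for $M\ge3$ the dual graph
is a simple triangulation, and each face has at least three edges.

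\begin{thm}[Counting identity]\label{thm:count}
A minimizer with at least two regions, areas $A_i$, and $M$ bounded faces
satisfies
$$L=2\sum_ip_iA_i,\qquad \sum_ip_i(P_i-2p_iA_i)=\sqrt3\,(M-1).$$
\end{thm}

The first formula is from \cite{CH}. We have not found the second in the
literature.

\begin{proof}
On the edge $fg$, let $h_{fg}$ be the derivative of $\Phi_f$ along the
normal pointing into $f$. Then $h_{fg}+h_{gf}=1$. By the divergence
theorem the integral of $h_{fg}$ around $\partial f$ is
$2p_f\operatorname{area}(f)$ for a bounded face, and it is $0$ for the
unbounded face. This gives the first formula.

The second derivative of $\Phi$ with respect to arclength on the edge is
given by
\begin{equation}\label{eq:second}
-\Phi''=p_f-(p_f-p_g)h_{fg}=p_f(1-h_{fg})+p_g(1-h_{gf}).
\end{equation}
So the integral of $-\Phi''$ over all edges is $\sum p_i(P_i-2p_iA_i)$.
At a vertex of faces $f,g,k$, the derivative of $\Phi$ along the edge
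$fg$, directed away from the vertex, is
\begin{equation}\label{eq:first}
\partial_{fg}\Phi=(2h_{fk}-h_{fg})/\sqrt3=(2h_{gk}-h_{gf})/\sqrt3 .
\end{equation}
Adding all six such expressions shows that the three derivatives have
sum $\sqrt3/2$. The integral of $-\Phi''$ therefore also equals
$2(M-1)\sqrt3/2$.
\end{proof}

We also need the known description of triangular faces \cite{We,W}.

\begin{lemma}\label{lem:tri}
A bounded face $f$ with exactly three neighbors $g,k,l$ is the set
$\{\Phi_f>\max(\Phi_g,\Phi_k,\Phi_l)\}$. At its vertex opposite to $g$
we have $\Phi_f>\Phi_g$. Replacing $\Phi$ on $f$ by
$\max(\Phi_g,\Phi_k,\Phi_l)$ removes $f$ and prolongs the three incoming
edges to a new $120^\circ$ vertex.
\end{lemma}

\begin{proof}
Apply a M\"obius map that makes the vertices of $f$ equilateral and
positively oriented. The angles then force the image of $f$ to be a
Reuleaux triangle, which is the intersection of its three disks. The
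circles $\Phi_g=\Phi_k$, etc., become its axes of symmetry.
\end{proof}

\section{The proof of the main result}

In this section we deduce the main result from Theorem~\ref{thm:iso}.

The \emph{regular $m$-flower}, for $4\le m\le6$, consists of a central
cell and $m$ petals, all of area $1$. It has $m$-fold rotational
symmetry, the petals are separated by radial segments, and all edges are
arcs or segments meeting at $120^\circ$. Its perimeter is
$$\sqrt{2\beta_-}+\sqrt{2(m+1)\beta_+},\qquad
\beta_\pm=2\pi\pm\frac{m\pi}3\pm\frac{m\sin(\pi/m\pm\pi/6)}{\sin(\pi/m)}.$$
For $m=4,5,6$ this is $13.746\ldots$, $15.776\ldots$, $17.928\ldots$.

\begin{thm}[Five, six, and seven cells]\label{thm:main}
For $N=5,6,7$ there is exactly one cluster of $N$ unit areas of least
perimeter, up to isometries and null sets.
\begin{enumerate}
\item For $N=7$ it is the regular $6$-flower, of perimeter
$2\sqrt{14\pi+21\sqrt3}$.
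\item For $N=6$ it is the regular $5$-flower.
\item For $N=5$ it consists of a chain of four cells with $3,4,4,3$
edges and a fifth cell adjacent to all four. Every cell meets the
exterior, the cluster has an axis of symmetry, and $13.54<L<13.59$. It
is determined by its pressures, which are the unique solution of
\eqref{eq:system} in the cone \eqref{eq:cone}.
\end{enumerate}
\end{thm}

We need a competitor for $N=5$. Take a convex path of four segments, of
lengths $0.788$, $0.567$, $0.567$, $0.788$, with angles of $120^\circ$.
At each of its three corners add a third segment of length $0.788$ at
$120^\circ$. Join consecutive free ends by circular arcs so as to form
five unit areas. The arcs of the cells with three, four, and five edges
turn through less than $\pi$, $1.96$, and $\pi/3$. Their lengths are less
than $2.144$, $1.599$, and $1.029$. The perimeter is less than $13.59$.

Fix a minimizer. Then $L\le L^*$, where
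$$L^*=13.59,\quad15.777,\quad17.929\qquad(N=5,6,7).$$
By Theorem~\ref{thm:count} the mean pressure is $\bar p=L/(2N)$. Put
$$p^*=\frac{L^*}{2N},\qquad x_i=p_i-\bar p,\qquad
V=\Bigl(\sum x_i^2\Bigr)^{1/2},\qquad r=\sqrt{1-1/N}.$$
Since $\sum x_i=0$, we have $|x_i|\le rV$. The counting identity becomes
\begin{equation}\label{eq:count}
2\sqrt3\,(M-1)+4V^2=2\bar p\,(L-B)+2\sum x_iP_i .
\end{equation}

\begin{lemma}\label{lem:conn}
Every region is connected, and there are no empty chambers. Moreover,
$V\le1.05$, $|x_i|\le0.98$, $0<p_i<2.3$, $P_i\le5.21$, and $B\le11.05$.
\end{lemma}

\begin{proof}
The classical isoperimetric inequality gives $P_i\ge2\sqrt\pi$ and
$B\ge2\sqrt{\pi N}$. In particular,
\begin{equation}\label{eq:pbar}
\bar p\ge\tfrac12\sqrt\pi\,(1+N^{-1/2})>1.22 .
\end{equation}
Put $Z=\sum(P_i-2\sqrt\pi)=2L-B-2\sqrt\pi N$ and
$Y=2\bar p(L-B)-2\sqrt3(N-1)$. For $N=5,6,7$ we get
$$Z\le1.529,\ 1.602,\ 1.665,\qquad Y\le1.537,\ 1.333,\ 1.115 .$$
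Since $\sum x_iP_i\le rVZ$, Equation~\eqref{eq:count} gives
$$2\sqrt3\,(M-N)\le Y+2rZV-4V^2\le Y+Z^2/4<2\sqrt3 .$$
Hence $M=N$. Now $4V^2\le Y+2rZV$ gives $V\le1.05$, and the bounds on
$x_i$ and $p_i$ follow. Finally, $P_i\le2\sqrt\pi+Z$ and
$B\le2L^*-2\sqrt\pi N$.
\end{proof}

From now on we call the regions \emph{cells}. Let $n$ be the number of
\emph{boundary} cells, those adjacent to the exterior, and let $I=N-n$
be the number of \emph{interior} cells. An edge is \emph{outer} if it
borders the exterior, and \emph{inner} otherwise. Let $n_i$ be the
number of edges of cell $i$, so that $3\le n_i\le N$ and
$\sum n_i=6N-6-n$. For a boundary cell, \eqref{eq:norm} gives
$$\Phi_i=\tfrac12p_i(\rho_i^2-|z-o_i|^2),\qquad\rho_i=1/p_i .$$
Its outer edge lies on the boundary of the disk $D_i=\{\Phi_i>0\}$. For
adjacent boundary cells,
\begin{equation}\label{eq:centers}
|o_i-o_j|^2=\rho_i^2-\rho_i\rho_j+\rho_j^2 .
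\end{equation}

Let $K_i$ be the sum of the curvatures of the edges of cell $i$. Let $X$
be the sum of $x_i$ over the interior cells.

\begin{lemma}\label{lem:local}
We have
\begin{gather*}
s_i:=P_i-3.536-0.0286\,n_i-0.018\,K_i\ge0,\\
B\ge B_0+X/8,\qquad B_0:=\sqrt{4\pi N+\pi n/2}+0.1504\,n-np^*/8 .
\end{gather*}
\end{lemma}

\begin{proof}
We use the inequality $P-A'/P\le(1+t)P-2\sqrt{tA'}$, valid for $t,A'>0$.

For a cell, apply Theorem~\ref{thm:iso} with $\epsilon=1$ and
$\lambda^2=0.0333$. Inner edges have $|\kappa_e|\le\sqrt2\,V$. So
Lemma~\ref{lem:conn} gives $-1.1\le\sigma_e\le3.26$ for all edges, and
$-1/4\le\lambda\sigma_e\le0.6$. With $t=0.85$ we obtain
$$P_i\ge\frac{2\sqrt{0.85\,(4\pi-2\pi n_i\lambda^2)}+2cn_i\lambda}{1.85}
+0.018\,K_i .$$
The fraction is concave in $n_i$. It exceeds $3.6219$ at $n_i=3$ and
$3.7365$ at $n_i=7$. Hence $s_i\ge0$.

For the outer boundary, take $\epsilon=-1$ and $\lambda=1/2$. The outer
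edge of cell $i$, of length $\ell$, has $\sigma=p_i-2\pi/B$. By
\eqref{eq:pbar}, $\sigma\ge\bar p-0.98-\sqrt{\pi/N}>-1/2$. Also
$2\pi/B>0.56$. Each inner edge of the cell has curvature at least
$p_i-2.3$, so \eqref{eq:GB} gives
$$2.3\,\ell\le\pi+(2.3-p_i)P_i\le\pi+5.21\,(1.74-\sigma).$$
This implies $\sigma\ell<3.2$, so Theorem~\ref{thm:iso} applies. Take
$t=1$, and note that $\sum\kappa_e=n\bar p-X$.
\end{proof}

The least perimeters of two and of three unit areas exceed $6.359$ and
$8.793$ \cite{F,W}. The edges of interior cells are inner edges. So
$I\ge3$ would give $L>2\sqrt{\pi N}+8.793>L^*$. In the same way, $I=2$
is impossible for $N=5$. Call the cluster a \emph{flower} if $I=1$ and
the interior cell is adjacent to all the others. Three cases remain.

\subsection{Case $I\ge1$, not a flower}\label{sec:other}

We show that this case does not occur. Sum the inequalities $s_i\ge0$.
By skew symmetry, the inner edges drop out of $\sum K_i=n\bar p-X$. With
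the value of $\sum n_i$ and the bound for $B$, this gives
\begin{equation}\label{eq:S}
\sum s_i\le S_0-0.107X,
\end{equation}
where
$$S_0=2L^*-B_0-3.536N-0.0286\,(6N-6-n)-0.018\,np^* .$$
Skew symmetry also gives
$$\sum x_iK_i=\sum_{\text{inner edges}}(x_i-x_j)^2
+\sum_{\text{boundary cells}}x_ip_i\le(N+1)V^2-\bar pX .$$
Let $d^2$ be an upper bound for $\sum(n_i-4)^2$. Then
$\sum x_in_i\le dV$. Also $\sum x_is_i\le rV\sum s_i$. We insert these
three estimates in \eqref{eq:count} and use $\bar p\le p^*$. With
$E=2p^*(L^*-B_0)-2\sqrt3(N-1)$, the result is
\begin{multline}\label{eq:master}
\bigl(4-0.036(N+1)\bigr)V^2\\
\le E-0.286\,p^*X+2V\bigl(r(S_0-0.107X)+0.0286\,d\bigr).
\end{multline}
Here are the constants, with $B_0$ rounded down and the others up.
$$\begin{array}{c|ccccc}
(N,n)&(7,6)&(7,5)&(6,5)&(6,4)&(5,4)\\ \hline
B_0&9.8105&9.7402&9.0545&8.9820&8.2356\\
E&0.010&0.190&0.357&0.547&0.697\\
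S_0&0.300&0.364&0.451&0.518&0.595
\end{array}$$
We may always take $d^2=6,16,32$ for $N=5,6,7$. Indeed, over all $N+1$
faces the numbers $y=n_f-4$ have sum $2N-10$, and they satisfy
$(y+1)(y-N+4)\le0$.

Inequality~\eqref{eq:master} says that the pressures are nearly equal.
The Gauss--Bonnet formula will force them apart. Let $Q$ be the sum of
$6-n_i$ over the interior cells. Call an edge \emph{mixed} if it
separates an interior cell from a boundary cell. Let $T$ be the total
length of the mixed edges, and $t_i$ their length on cell $i$. Put
$g_i=t_i$ for interior cells and $g_i=-t_i$ for boundary cells. Summing
\eqref{eq:GB} over the interior cells gives
\begin{equation}\label{eq:charge}
Q\pi/3=\sum g_ix_i .
\end{equation}

Suppose we know that $X\ge\xi$, $V\le W$, and $n_i\le k$ for all $i$. Set
\begin{align*}
\Pi&=3.536+0.0286\,k+0.018\,(k+\tfrac12)W+S_0-0.107\,\xi,\\
\ell^*&=\Pi-2.48,\qquad \mu=\sqrt{In/N}.
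\end{align*}
Set $T^*=\Pi$ if $I=1$, and $T^*=L^*-B_0-\xi/8$ if $I=2$.

\begin{lemma}
We have
\begin{equation}\label{eq:a}
Q\pi/3\le W\sqrt{T^*(\Pi+I\ell^*)} .
\end{equation}
Moreover, whenever the right-hand side is positive,
\begin{equation}\label{eq:b}
X\ge\frac{\mu^2}{T^*}\Bigl(\frac{Q\pi}3
-W\sqrt{n(I\ell^*)^2/4+(I-1)\Pi^2/2}\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $K_i\le(n_i+\frac12)V$ for an interior cell. For a
boundary cell we must add $\bar p$. So \eqref{eq:S} gives $P_i\le\Pi$
for interior cells and $P_i\le\Pi+0.025$ for all cells. Since also
$T\le L-B$, we have $T\le T^*$.

An inner edge is straight or concave as seen from one of its two cells.
The rest of the boundary of that cell, closed up by the chord of the
edge, has signed area at least $1$. By Dido's inequality it has length
at least $\sqrt{2\pi}>2.506$. Thus every inner edge has length at most
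$\ell^*$.

It follows that $t_i\le\Pi$ for interior cells and $t_i\le I\ell^*$ for
boundary cells. On each of the two classes the $t_i$ have sum $T$. Hence
$|g|^2\le T(\Pi+I\ell^*)$, and \eqref{eq:a} follows from
\eqref{eq:charge}.

Let $g'$ be obtained from $g$ by subtracting its mean on each class.
Then $Q\pi/3=TX/\mu^2+\sum g_i'x_i$. Numbers in an interval of length
$b$ have variance at most $b^2/4$. For $I\le2$ this gives
$|g'|^2\le n(I\ell^*)^2/4+(I-1)\Pi^2/2$, and \eqref{eq:b} follows.
\end{proof}

If $I=1$, the interior cell has fewer than $n$ edges, so $Q\ge7-n$.
Suppose that $I=2$. There are $n$ outer edges and at least $n$ edges
between boundary cells. So at most $n+3$ edges belong to interior cells,
and at most one belongs to both. Hence $Q\ge8-n$. Finally, if
$(N,n)=(6,5)$ and $Q=2$, the cells form a ring of four around the
interior cell, with a triangle inserted at an outer vertex. They have
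$3,4,4,4,5,5$ edges, so here we may take $k=5$ and $d^2=3$.

Each row of the next table is computed in three steps.
\begin{enumerate}
\item Cauchy--Schwarz gives $X\ge-\mu V$. Substitute this in
\eqref{eq:master} and solve the quadratic inequality to get $V\le W_1$.
\item With $W=W_1$ and $\xi=-\mu W_1$ we have $\Pi\le\Pi_1$. Then
\eqref{eq:b} gives $X\ge\xi_2$.
\item Substitute $X\ge\xi_2$ in \eqref{eq:master} to get $V\le W_2$.
With $W=W_2$ and $\xi=\xi_2$ we have $\Pi\le\Pi_2$, and the right-hand
side of \eqref{eq:a} is at most $U$.
\end{enumerate}
$$\begin{array}{cccc|ccc|ccc}
(N,n)&Q&k&d^2&W_1&\Pi_1&\xi_2&W_2&\Pi_2&U\\ \hline
(7,6)&\ge1&7&32&0.354&4.12&0.069&0.214&4.06&1.03\\
(7,5)&\ge3&7&32&0.519&4.24&0.099&0.375&4.15&2.94\\
(6,5)&2&5&3&0.540&4.24&0.202&0.416&4.15&2.05\\
(6,5)&3&6&16&0.568&4.29&0.386&0.402&4.17&1.99\\
(6,4)&\ge4&6&16&0.684&4.40&0.156&0.545&4.28&3.99\\
(5,4)&3&5&6&0.704&4.42&0.321&0.569&4.30&2.92
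\end{array}$$
In every row $U<Q\pi/3$, which contradicts \eqref{eq:a}.

\subsection{Case of a flower}

Let $F_0$ be the interior cell, and let $F_1,\ldots,F_m$ be the petals
in cyclic order, $m=N-1$. Call the edges between petals \emph{spokes}.
The bound $W_1$ above did not use $Q$, so
\begin{equation}\label{eq:Vflower}
V\le0.704,\quad0.568,\quad0.354\qquad(N=5,6,7).
\end{equation}
In particular all pressures are less than $2$. Choose the origin so that
$\Phi_0=\frac12p_0(\omega-|z|^2)$.

We claim that $\omega>0$. On a spoke, $\Phi$ vanishes at the outer end
and has derivative $\sqrt3/2$ there. If $\omega\le0$, it must vanish
again on the spoke. The spoke between $F_i$ and $F_j$ then contains both
points of $\partial D_i\cap\partial D_j$. Their distance is
$\sqrt3\,(p_i^2-p_ip_j+p_j^2)^{-1/2}>\sqrt3/2$. This gives
$L>2\sqrt{\pi N}+2\sqrt\pi+m\sqrt3/2>L^*$, a contradiction.

Write $\omega=R^2$. Apply \eqref{eq:norm} at the origin to $\Phi_j$ and
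to $\Phi_j-\Phi_0$. We find $\Phi_j(0)=\frac12(p_0-p_j)R^2$. Hence
\begin{equation}\label{eq:Psi}
\Psi_j:=\Phi_j-\tfrac12\Phi_0=b_j\cdot z-\tfrac12q_j(|z|^2+R^2),
\end{equation}
where $q_j=p_j-p_0/2$, $b_j=p_jo_j$, and
\begin{equation}\label{eq:bj}
|b_j|^2=1-p_0^2R^2/4+q_j^2R^2 .
\end{equation}
Let $\iota$ be the inversion in the circle $|z|=R$, which we call the
\emph{mirror}. With $J=R^2/|z|^2$ we have
$$\Phi_0\circ\iota=-J\Phi_0,\qquad\Psi_j\circ\iota=J\Psi_j,\qquad
\Phi_j\circ\iota=J(\Phi_j-\Phi_0).$$

\begin{lemma}
The inversion $\iota$ exchanges the two ends of each spoke, and it
exchanges $F_0$ with the exterior. The closure of $F_0$ lies inside the
mirror, and $p_0R<\sqrt3$.
\end{lemma}

\begin{proof}
The inner end of the spoke between $F_i$ and $F_j$ is mapped to a point
of $\partial D_i\cap\partial D_j$. The two points of this set are
distinguished by the sign of $\det(\nabla\Phi_i,\nabla\Phi_j)$. The
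cyclic order of $(F_0,F_i,F_j)$ at the inner end is opposite to that of
$(\text{exterior},F_i,F_j)$ at the outer end, and $\iota$ reverses
orientation. So the image is the outer end.

An edge is determined by its oriented circle and its ordered endpoints.
Hence $\iota$ maps $\partial F_0$ onto the outer boundary. These curves
are disjoint, so neither meets the mirror. The curve $\partial F_0$ is
the one inside, and $\iota$ maps $F_0$ onto the exterior.

Therefore $N=\int_{\mathbb R^2\setminus F_0}R^4|z|^{-4}$. Among sets
$F_0$ of area $1$, the centered disk minimizes this integral. So
$N\ge\pi^2R^4$. With $p_0\le p^*+rV$ and \eqref{eq:Vflower}, we get
$p_0R<1.68$.
\end{proof}

Define $\alpha\in(\pi/6,\pi/2)$ by $\cos\alpha=p_0R/2$. Equation
\eqref{eq:bj} says that $|o_j|^2=\rho_j^2+R^2-2\rho_jR\cos\alpha$. So the
part of $D_j$ outside the mirror is a crescent with angles $\alpha$. The
set
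$$\Lambda_j=\{\Phi_j>\max(0,\Phi_0)\}=\{\Psi_j>|\Phi_0|/2\}$$
is formed from this crescent and its inverse. It is a lens with angles
$2\alpha$. One side of the lens carries the outer edge of $F_j$, and the
other carries the edge between $F_j$ and $F_0$. Let $\Lambda_j^0$ be the
part of $\Lambda_j$ in the sector with vertex $0$, axis $b_j$, and
half-angle
$$\delta_j=\arcsin\frac1{2|b_j|}.$$
This is defined because $|b_j|\ge\sin\alpha>1/2$.

\begin{lemma}\label{lem:lens}
If $p_j\ge p_{j\pm1}$, then $F_j\subset\Lambda_j^0$. If
$p_j\le p_{j\pm1}$, then $F_j\supset\Lambda_j^0$.
\end{lemma}

\begin{proof}
Consider one spoke of $F_j$. By a M\"obius map, possibly followed by a
reflection, send $\Lambda_j$ to the wedge $|\arg z|<\alpha$. Arrange that
the outer end of the spoke is $te^{i\alpha}$, $t>0$, and that the outer
edge runs from there away from $0$. The mirror becomes the real axis.

The circle of the spoke is invariant under $\iota$, so it is symmetric
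about the real axis. Its normal at $te^{i\alpha}$, pointing into $F_j$,
is $e^{i(\alpha-\pi/6)}$. It follows that its radius is
$t\sin\alpha/\sin(\alpha-\pi/6)>t$, that it encloses $0$, and that $F_j$
is on its outside. Thus it is $tC$, where $C$ is a circle around $0$ that
depends only on $\alpha$. The spoke is the arc of $tC$ in the wedge. It
cuts off a tip of the lens, and this tip grows with $t$.

The image of the point at infinity lies on $t_0C$ for exactly one
$t_0>0$. In the original plane, the spoke is convex as seen from $F_j$
if $t>t_0$, straight if $t=t_0$, and concave if $t<t_0$. The same
discussion applies to the other spoke and the other tip.

The two straight positions lie on lines that are invariant under
$\iota$, and so pass through the origin. They are symmetric about the
axis $b_j$. By the angle condition, $o_j$ lies on the petal's side of
each, at distance $\rho_j/2$. So they cut out $\Lambda_j^0$.
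\end{proof}

Let $F_i$ and $F_j$ be petals of greatest and least pressure, and
suppose that $p_i>p_j$. By \eqref{eq:pbar} and \eqref{eq:Vflower},
$$q_i+q_j=p_i+p_j-p_0\ge\bar p-\sqrt3\,V>0 .$$
So $q_i>|q_j|$, and \eqref{eq:bj} gives $0<|b_i|-|b_j|<R(q_i-q_j)$. In
particular $\delta_i<\delta_j$. Rotate $\Lambda_i^0$ about the origin so
that $b_i$ has the direction of $b_j$. Since $|z|^2+R^2\ge2R|z|$,
Formula~\eqref{eq:Psi} then gives $\Psi_i<\Psi_j$ everywhere. Hence
$\Lambda_i^0$ has strictly smaller area than $\Lambda_j^0$. By
Lemma~\ref{lem:lens}, $F_i$ has smaller area than $F_j$, which is false.

Thus all petals have the same pressure, and $F_j=\Lambda_j^0$ for every
$j$. These sets are rotations of one another about the origin, so the
cluster is the regular $m$-flower. For $N=5$ this is impossible, because
$13.746>L^*$.

\subsection{Case $I=0$}

Consider an inner edge $ij$, of length $\ell$ and curvature
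$\kappa=p_i-p_j$. By \eqref{eq:norm}, $|\nabla\Phi_i|^2=1-2p_i\Phi$ on
the edge, and likewise for $j$. The tangential derivatives agree, so
$h_{ij}^2-h_{ji}^2=-2\kappa\Phi$. Thus $h_{ij}=\frac12-\kappa\Phi$, and
\eqref{eq:second} becomes $-\Phi''=\frac12(p_i+p_j)+\kappa^2\Phi$. Since
$\Phi\le\frac12\min(\rho_i,\rho_j)$, we get
\begin{equation}\label{eq:edge}
-\tfrac12(\rho_i+\rho_j)\Phi''\le1+\kappa^2\rho_i\rho_j .
\end{equation}
At a vertex of three cells $i,j,k$, Formula~\eqref{eq:first} becomes
\begin{equation}\label{eq:vertex}
\sqrt3\,\partial_{ij}\Phi=\tfrac12+(2p_k-p_i-p_j)\Phi .
\end{equation}
At each such vertex $\Phi>0$. To see this, note that the cells are dual
to a triangulated polygon, so some cell is a triangle. Apply
Lemma~\ref{lem:tri} to it, remove it, and repeat.

Multiply \eqref{eq:GB} by $\rho_i$ and sum over the cells. This gives
$$L=\frac\pi3\sum_i(6-n_i)\rho_i
+\sum_{\text{inner edges}}(1+\kappa^2\rho_i\rho_j)\,\ell .$$
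We bound the last sum from below by integrating \eqref{eq:edge}. An
outer vertex of cells $i,j$ contributes $\sqrt3(\rho_i+\rho_j)/4$. By
\eqref{eq:vertex}, a vertex of cells $i,j,k$ contributes
$$\frac{\rho_i+\rho_j+\rho_k
+\Phi\,[(p_i+p_j+p_k)(\rho_i+\rho_j+\rho_k)-9]}{2\sqrt3}
\ \ge\ \frac{\rho_i+\rho_j+\rho_k}{2\sqrt3}.$$
Hence $L\ge2\sum a(n_i)\rho_i$, where
$$a(t)=(6-t)\pi/6+(t+1)\sqrt3/12 .$$
Averaging this with $L=2\sum p_i$, we obtain
\begin{equation}\label{eq:outer}
L\ge2\sum_i\sqrt{a(n_i)}+\sum_i\frac{\bigl(p_i-\sqrt{a(n_i)}\bigr)^2}{p_i}.
\end{equation}

We have $\sum n_i=5N-6$ and $3\le n_i\le N$. No two triangles are
adjacent, so there are at most three. For $N=6$ and $N=7$, the sequence
$(n_i)$ is therefore majorized by $(6,5,4,3,3,3)$ and $(7,5,4,4,3,3,3)$.
Since $\sqrt a$ is concave, \eqref{eq:outer} gives $L>15.82$ and
$L>18.06$. Both exceed $L^*$. This completes the proof of
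Theorem~\ref{thm:main} for $N=6$ and $N=7$.

\subsection{Uniqueness for $N=5$}

We have shown that $I=0$. A pentagon has only one triangulation up to
symmetry. So there is a chain $F_1,F_2,F_3,F_4$ of cells with $3,4,4,3$
edges, all adjacent to a cell $F_0$ with five edges. The first term on
the right of \eqref{eq:outer} is $13.5402\ldots$. The second is
therefore less than $0.05$, and
$$p_0\le1.45,\qquad1.09\le p_2,p_3\le1.62,\qquad p_1,p_4\ge1.21 .$$
Thus the pressures lie in the convex cone of positive vectors with
\begin{equation}\label{eq:cone}
p_0+p_2\le3\min(p_1,p_3),\qquad p_0+p_3\le3\min(p_2,p_4).
\end{equation}

We finish with a monotonicity argument, in the spirit of those used for
fewer cells in \cite{F,Mn,PTo}. Two or three disks that satisfy
\eqref{eq:centers} are determined up to isometry by their pressures.
They define a standard double or triple bubble, whose $i$th cell is the
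set where $\Phi_i$ is positive and largest.

With $D_i$ and $D_k$ fixed, cell $i$ of the triple bubble grows as $p_j$
increases. Indeed, send the vertices of the double bubble $(i,k)$ to $0$
and $\infty$. Cell $j$ is then a Reuleaux triangle centered at $0$. As it
expands from a point until it reaches the image of infinity, $p_j$ runs
from $\infty$ to $0$. It does so monotonically, because $p_j$ determines
$D_j$.

Write $A(p_i;p_j)$ and $A(p_i;p_j,p_k)$ for the area of cell $i$ in the
double and the triple bubble.

\begin{lemma}\label{lem:half}
If $p_i+p_j\le3p_k$, then
$$\frac{\partial}{\partial p_j}A(p_i;p_j,p_k)\ge
\frac12\,\frac{\partial}{\partial p_j}A(p_i;p_j).$$
\end{lemma}

\begin{proof}
Fix $D_i$ and $D_k$, and let $p_j$ increase. The left-hand side is the
integral over the edge $ij$ of its normal velocity
$-\partial\Phi_j/\partial p_j$, which is nonnegative.

This edge is part of the middle arc of the double bubble $(i,j)$. It
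runs from the central vertex to the end of that arc which is separated
from $o_k$ by the line $o_io_j$. At the central vertex,
\eqref{eq:vertex} gives $\sqrt3\,\partial_{ij}\Phi\ge\frac12-p_k\Phi\ge0$.
Along the middle arc, $\Phi$ increases up to the midpoint and then
decreases. So the edge contains the half of the arc on the far side of
$o_io_j$ from $o_k$.

Put $u=\rho_j/\rho_i$ and $v=\rho_k/\rho_i$. By \eqref{eq:centers},
$$\cos\angle o_jo_io_k=\frac{2-u-v+uv}{2\sqrt{1-u+u^2}\sqrt{1-v+v^2}}.$$
Its derivative in $u$ has the sign of $v+uv-3u$, which is at most $0$ by
hypothesis. So the motion of $D_j$ is the sum of a motion symmetric
about the line $o_io_j$ and a rotation about $o_i$ toward $o_k$. On the
far half of the arc, the velocity due to the first has integral
$\frac12\partial A(p_i;p_j)/\partial p_j$. The velocity due to the second
is nonnegative there.
\end{proof}

Let $G_{ij}$ and $G_{ijk}$ be half the perimeters of the double and
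triple bubbles, as functions of the indicated pressures. The relations
$dL=\sum p_i\,dA_i$ and $L=2\sum p_iA_i$ show that the areas of their
cells are the negatives of the partial derivatives. Put
$$G=G_{012}+G_{023}+G_{034}-G_{02}-G_{03},\qquad
A_i(p)=-\partial G/\partial p_i .$$
Removing $F_1$ and $F_4$ from our cluster leaves the triple bubble
$(0,2,3)$. By Lemma~\ref{lem:tri}, putting $F_1$ back changes the cells
exactly as the passage from the double bubble $(0,2)$ to the triple
bubble $(0,1,2)$ does. The same holds for $F_4$. So $A_i(p)$ is the area
of $F_i$, and
\begin{equation}\label{eq:system}
A_i(p)=1\qquad(i=0,\ldots,4).
\end{equation}

The functions $A_i$ are homogeneous of degree $-2$. On the cone
\eqref{eq:cone} we have $\partial A_i/\partial p_j\ge0$ for $i\ne j$. For
the pairs $\{0,2\}$ and $\{0,3\}$, this follows from two applications of
Lemma~\ref{lem:half} and the symmetry of the Hessian of $G$. Every other
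pair occurs together in at most one term of $G$, and that term is a
triple bubble.

Let $p$ and $p'$ be distinct solutions of \eqref{eq:system} in the cone.
After exchanging them if necessary, $t=\max p_i'/p_i>1$. Let $i$ attain
the maximum. On the segment from $p'$ to $tp$, the $i$th coordinate is
constant and the others do not decrease. Hence
$$1=A_i(p')\le A_i(tp)=t^{-2},$$
a contradiction. So the solution is unique. Reversing the chain gives
$p_1=p_4$ and $p_2=p_3$.

The pressures determine the triple bubble $(0,2,3)$ up to isometry, and
then the two triangles inserted at its vertices. The minimizer is
therefore unique and symmetric. This completes the proof of
Theorem~\ref{thm:main}.

\section{Proof of the isoperimetric inequality}\label{sec:iso}

It remains to prove Theorem~\ref{thm:iso}. We begin with a refinement of
Hurwitz's proof \cite{Hu} of the classical inequality. Let $\varphi(s)$
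be the tangent angle of $\Gamma$ as a function of arclength. Put
$\psi=\varphi-2\pi s/P$, and rotate $\Gamma$ so that
$\int e^{i\psi}\,ds$ is real.

\begin{lemma}\label{lem:hurwitz}
$\displaystyle P-\frac{4\pi A}P\ge\int_\Gamma\sin^2\psi\,ds$.
\end{lemma}

\begin{proof}
Scale so that $P=2\pi$. Let $a_m$ and $c_m=(a_m+\overline{a_{-m}})/2$ be
the Fourier coefficients of $e^{i\psi}$ and $\cos\psi$. Then $c_0=a_0$.
Since the curve is closed, $a_{-1}=0$, and Green's formula gives
$$A/\pi=\sum_{m\ne-1}\frac{|a_m|^2}{m+1}.$$
We have $|a_1|^2/2=2|c_1|^2$. For $m\ge2$, Cauchy--Schwarz gives
$$\frac{|a_m|^2}{m+1}\le\frac{(|a_{-m}|+2|c_m|)^2}{m+1}
\le\frac{|a_{-m}|^2}{m-1}+2|c_m|^2 .$$
Hence $A/\pi\le c_0^2+2\sum_{m\ge1}|c_m|^2$, which is the mean value of
$\cos^2\psi$.
\end{proof}

Put $\Delta_e=\sigma_e\ell_e$. The total turning of $\Gamma$ is $2\pi$,
so $\sum\Delta_e=n\pi/3$. Define
$$y(\Delta)=c+\frac{\Delta-\pi/3}{8c},$$
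so that $\sum y(\Delta_e)=nc$. By Lemma~\ref{lem:hurwitz}, the theorem
follows by summation once we show, for each arc, that
\begin{equation}\label{eq:arc}
\int_e\sin^2\psi\,ds\ge2\lambda\,y(\Delta_e)-\lambda^2\sigma_e .
\end{equation}
We drop the index $e$ and write $u=\lambda\sigma$.

\subsection{Case $\sigma\le0$}
Here $y(\Delta)\le y(0)<-0.133$ and $u\ge-1/4$. So the right-hand side of
\eqref{eq:arc} is negative.

In the remaining cases $\sigma>0$. Then $\psi$ runs at speed $\sigma$
through an interval of length $\Delta$, and the integral in
\eqref{eq:arc} is at least $(\Delta-|\sin\Delta|)/(2\sigma)$. It is
enough to prove
\begin{equation}\label{eq:last}
\tfrac12(\Delta-|\sin\Delta|)\ge2uy(\Delta)-u^2 .
\end{equation}
We may assume that $y(\Delta)\ge0$.

\subsection{Case $\sigma>0$, $\Delta\le3.3$}
The right-hand side of \eqref{eq:last} is at most $y(\Delta)^2$. If
$\pi\le\Delta\le3.3$, this is less than $1.53$, while the left-hand side
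is at least $\pi/2$.

Let $\Delta_0$ be the zero of $y$. On $[\Delta_0,\pi]$ put
$$f(\Delta)=\tfrac12(\Delta-\sin\Delta)-y(\Delta)^2 .$$
Then $f(\pi/3)=f'(\pi/3)=0$ and
$f''=\frac12\sin\Delta-1/(32c^2)$. So $f$ is convex on an interval around
$\pi/3$, and it is nonnegative there. It is concave on the two remaining
intervals, and it is positive at $\Delta_0$ and at $\pi$. Hence $f\ge0$.

\subsection{Case $\sigma>0$, $\Delta>3.3$}
By hypothesis $u\le0.6$, and $y(\Delta)>0.6$. So
$$2uy(\Delta)-u^2\le1.2\,y(\Delta)-0.36<0.499\,\Delta-0.52
<\tfrac12(\Delta-1).$$
This proves \eqref{eq:last}, and with it Theorem~\ref{thm:iso}.

\section{Concluding Remarks}

The counting identity does not require equal areas. For any minimizer it
bounds the number of components, empty chambers included, by
$$M\le1+\frac1{8\sqrt3}\sum_i\frac{P_i^2}{A_i}.$$
An upper bound for the isoperimetric ratios of the regions thus gives
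topological information at once.

We have not treated $N\ge8$. A cell with at least seven edges or a
second interior cell must then be considered as a serious competitor.
With two interior cells we have no substitute for the inversion that
makes a flower regular.

\begin{thebibliography}{99}

\bibitem{CH} C. Cox, L. Harrison, M. Hutchings, S. Kim, J. Light,
A. Mauer, M. Tilton, The shortest enclosure of three connected areas in
$\mathbb R^2$, Real Anal. Exchange 20 (1994/95), 313--335.

\bibitem{CG} S. J. Cox, F. Graner, M. F. Vaz, C. Monnereau-Pittet,
N. Pittet, Minimal perimeter for $N$ identical bubbles in two
dimensions: calculations and simulations, Phil. Mag. 83 (2003),
1393--1406.

\bibitem{F} J. Foisy, M. Alfaro, J. Brock, N. Hodges, J. Zimba, The
standard double soap bubble in $\mathbb R^2$ uniquely minimizes
perimeter, Pacific J. Math. 159 (1993), 47--59.

\bibitem{H1} T. C. Hales, The honeycomb conjecture, Discrete Comput.
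Geom. 25 (2001), 1--22.

\bibitem{H2} T. C. Hales, The honeycomb problem on the sphere, arXiv
preprint, November 2002.

\bibitem{Hu} A. Hurwitz, Sur le probl\`eme des isop\'erim\`etres,
C. R. Acad. Sci. Paris 132 (1901), 401--403.

\bibitem{MN} E. Milman, J. Neeman, The structure of isoperimetric
bubbles on $\mathbb R^n$ and $\mathbb S^n$, Acta Math. 234 (2025).

\bibitem{Mn} A. Montesinos Amilibia, Existence and uniqueness of
standard bubble clusters of given volumes in $\mathbb R^N$, Asian J.
Math. 5 (2001), 25--31.

\bibitem{M} F. Morgan, Soap bubbles in $\mathbb R^2$ and in surfaces,
Pacific J. Math. 165 (1994), 347--361.

\bibitem{Mo} C. Moukarzel, Geometrical consequences of foam equilibrium,
Phys. Rev. E 55 (1997), 6866--6880.

\bibitem{PTa} E. Paolini, A. Tamagnini, Minimal clusters of four planar
regions with the same area, ESAIM Control Optim. Calc. Var. 24 (2018),
1303--1331.

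\bibitem{PTo} E. Paolini, V. M. Tortorelli, The quadruple planar bubble
enclosing equal areas is symmetric, Calc. Var. Partial Differential
Equations 59 (2020), Paper 20.

\bibitem{SM} J. M. Sullivan, F. Morgan (eds.), Open problems in soap
bubble geometry, Internat. J. Math. 7 (1996), 833--842.

\bibitem{We} D. Weaire, The equilibrium structure of soap froths:
inversion and decoration, Phil. Mag. Lett. 79 (1999), 491--495.

\bibitem{W} W. Wichiramala, Proof of the planar triple bubble
conjecture, J. Reine Angew. Math. 567 (2004), 1--49.

\end{thebibliography}
\end{document}
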